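# The scope of the Axler–Zheng theorem: all radial weights, all convex domains, and a counterexample of finite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the radial weights on the disc for which the Berezin transform detects compactness, both for one Toeplitz operator and for the Toeplitz algebra. We prove the reproducing kernel thesis for one Toeplitz operator for every radial weight. We then prove the Axler–Zheng theorem on every convex domain with every log-concave weight, and on finite type domains in $\mathbb C^2$. Finally, we show that it fails on a bounded pseudoconvex domain in $\mathbb C^3$ with real-analytic boundary.

## 1. Introduction

Let $A^2\subset L^2$ be a weighted Bergman space on a domain $\Omega$. Write $P$ for the projection, $K(z)$ for the kernel on the diagonal, and $k_z$ for the normalized kernels. Let $\mathfrak T$ be the closed algebra generated by the operators $T_uf=P(uf)$ with $u$ bounded, and put $\widetilde S(z)=\langle Sk_z,k_z\rangle$. Limits in $z$ are taken as $z$ leaves every compact subset of $\Omega$. We study the property

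**(AZ)** Every $S\in\mathfrak T$ with $\widetilde S\to0$ is compact.

The converse implication holds in all spaces below, because $k_z\to0$ weakly.

**Previous results.** Axler and Zheng [AZ] proved the criterion for finite sums of finite products on the disc, and Engliš [En] on bounded symmetric domains. Property (AZ) is known for the ball [Su, MSW], Fock spaces [BI, IMW], bounded symmetric domains [Ha] and strongly pseudoconvex domains [WX]. Thullen domains are treated in [HW]. On general convex or weakly pseudoconvex domains, the results I know require special symbols, such as positive ones or ones continuous up to the boundary [ČŞ].

For radial weights in the doubling class $\widehat{\mathcal D}$, Li and Wang [LW] proved the criterion for a single $T_u$, and found one such weight for which it fails for a product. They asked for the precise relation between compactness in $\mathfrak T$ and the reproducing kernel theses on radial spaces. Duan, Hong, Wang and Wang [DHWW] then proved (AZ) for the two-sided doubling class $\mathcal D$.

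**New results.** Let $\mu$ be any finite positive measure on $(0,1)$ that charges every interval $(r,1)$. Let $A^2_\mu$ be the Bergman space of $d\mu(r)\,d\theta/2\pi$. Put
$$\psi(t)=\log\int r^{2t}d\mu,\qquad D(x,y)=\frac{\psi(x)+\psi(y)}2-\psi\Big(\frac{x+y}2\Big),$$
with $D=\infty$ if an argument is negative.

**Theorem 1.**

(a) *For every $\mu$ and every bounded $u$, the operator $T_u$ is compact if and only if $\|T_uk_z\|\to0$.*

(b) *The condition $\widetilde{T_u}\to0$ implies compactness for all bounded $u$ if and only if the following holds.*

**(E)** *For every $A$ there are $B,\delta>0$ such that, whenever $L=y-x>0$ and $D(x,y)\le A$,*
$$\min\{D(x-\delta L,y),\,D(x,y+\delta L)\}\le B.$$

(c) *The following are equivalent:*

1. *(AZ) holds on $A^2_\mu$.*
2. *For bounded $u,v$, the condition $\|T_uT_vk_z\|\to0$ implies that $T_uT_v$ is compact.*
3. *$\psi$ is self-concordant: $|\psi'''|\le C(\psi'')^{3/2}$ on $[1,\infty)$.*

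Section 3.6 draws these consequences. All $\widehat{\mathcal D}$-weights satisfy (E), which recovers the main theorem of [LW], and among them (AZ) holds exactly on $\mathcal D$. Every weight $e^{-V}$ with $V$ radial and subharmonic has (AZ). For some smooth weights the Berezin criterion fails even for one $T_u$.

**Theorem 2.** *(AZ) holds*

(a) *on $A^2(\Omega,e^{-V})$, for every convex domain $\Omega\subseteq\mathbb C^d$ and every convex $V:\Omega\to\mathbb R$ for which this space is nonzero;*

(b) *on $A^2(\Omega)$, for every smoothly bounded pseudoconvex domain $\Omega\subset\mathbb C^2$ of finite type.*

Part (a) assumes no smoothness, boundedness or symmetry. Part (b) fails one dimension higher.

**Theorem 3.** *The domain*
$$\Omega=\big\{(x,y,w)\in\mathbb C^3:\ |w|^2+|(x^2-y^4)(y^2-x^4)|^2+|2x|^{24}+|2y|^{24}<1\big\}$$
*is bounded and pseudoconvex, with real-analytic boundary, hence of finite type. There are bounded real functions $u,v$ such that $T_uT_v$ is not compact on $A^2(\Omega)$, although its Berezin transform vanishes at the boundary.*

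We work only in Hilbert spaces, and we do not decide the Berezin criterion for a single $T_u$ on this last domain. Sections 3, 4 and 5 are independent, and their notation is local.

## 2. Two tools

**Polarization.** Let $F_j(\zeta,\zeta')$ be locally uniformly bounded on the square of a domain, holomorphic in $\zeta$ and antiholomorphic in $\zeta'$. If $F_j(\zeta,\zeta)\to0$ pointwise, then $F_j\to0$ locally uniformly, because every normal limit vanishes on the diagonal. This standard device is also used in [LW].

**Lemma 4.** *Assume $k_z\to0$ weakly. Let $|u_j|,|v_j|\le1$ have compact supports that leave every compact set, and put $S_j=T_{u_j}T_{v_j}$. Suppose $\inf\|S_j\|>0$ and $\sup_z|\widetilde S_j(z)|\to0$. Then some $S=T_uT_v$ is noncompact with $\widetilde S\to0$. The same holds with $\|Sk_z\|$ in place of $|\widetilde S(z)|$ throughout, and for single operators $S_j=T_{u_j}$, $S=T_u$.*

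*Proof.* The operators $T_{u_j},T_{v_j}$ are compact, and they and their adjoints tend strongly to $0$. Take unit vectors $f_j$ with $S_j^*S_jf_j=\|S_j\|^2f_j$. Then $f_j\to0$ weakly. Pass to a subsequence on which supports with different indices are disjoint, $\sup|\widetilde S_j|\le2^{-j}$, and
$$\|T_{u_i}T_{v_j}\|+\|S_if_j\|\le2^{-i-j}\qquad(i\ne j).$$
Put $u=\sum u_j$ and $v=\sum v_j$. Then $S$ is the strong sum $\sum S_j$ plus a compact operator. So $\liminf\|Sf_j\|>0$, and $\widetilde S$ is a uniform limit of functions vanishing at the boundary. The variants have the same proof. ∎

## 3. Radial weights

### 3.1. Windows and packets

The functions $h_t(r)=r^te^{-\psi(t)/2}$ are unit vectors in $L^2(\mu)$, and $e_n=h_ne^{in\theta}$, $n\ge0$, is an orthonormal basis of $A^2_\mu$. We have $\psi''>0$ and $\psi'\uparrow0$. The measures $h_t^2\mu$ concentrate at $r=1$, so $h_t\to0$ weakly. Also $K(z)\to\infty$, so $k_z\to0$ weakly.

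For $J=[x,y]$ put $D(J)=D(x,y)$ and $\Delta_J(t)=\operatorname{dist}(t,\mathbb R\setminus J)$. Then
$$\langle h_x,h_y\rangle=e^{-D(J)},\qquad \|h_x-h_y\|^2\le2D(J),\qquad D(J)=\tfrac12\int\Delta_J\,\psi''.\tag{1}$$
Thus $D$ is monotone and superadditive on intervals, $D(x,y)\to\infty$ as $y\to\infty$, and $D(x,y)\le(y-x)|\psi'(x)|$.

A *window* is a sequence of intervals $J=[x,y]$ with $y\to\infty$ and $0<\inf D(J)\le\sup D(J)<\infty$. Then $x\to\infty$ and $L=y-x\to\infty$. We suppress the index of the sequence. When proving that a quantity tends to zero, we pass freely to subsequences.

Define $r_J$ by $2L\log r_J=\psi(y)-\psi(x)$, so that $r_J\to1$. Put
$$t_n=\frac{n-x}L,\qquad \phi(t)=\psi(x+Lt)-(1-t)\psi(x)-t\psi(y).$$
The convex function $\phi$ vanishes at $0$ and $1$, and $\phi(\frac12)=-D(J)$. Hence
$$-2D(J)\le\phi\le0\ \text{ on }[0,1],\qquad \phi(t)\ge2D(J)\operatorname{dist}(t,[0,1])\ \text{ elsewhere}.\tag{2}$$

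A *packet* on $J$ is a sequence
$$f=L^{-1/2}\sum_{n\in J}g(t_n)e^{-in\theta}e_n.$$
The centre $\theta$ and the profile $g$ may vary along the sequence. The profiles must be uniformly bounded, and equicontinuous on compact subsets of $(0,1)$. Uniformly bounded convex profiles qualify.

**Lemma 5.** *Let $S$ be bounded. If $\widetilde S\to0$, then $\langle Sf,f'\rangle\to0$ for packets on $J$ whose centres differ by $O(1/L)$. If $\|Sk_z\|\to0$, then $\|Sf\|\to0$ for every packet.*

*Proof.* A difference $O(1/L)$ can be absorbed in the profile, so assume the centres agree. For $|\operatorname{Re}\zeta|<\inf D(J)$ put
$$\Lambda(\zeta)=L^{-1/2}\sum_{n\ge0}e^{\zeta t_n-\phi(t_n)/2}e^{-in\theta}e_n.$$
By (2), these vectors are uniformly bounded on closed substrips. Each is a multiple of $k_z$, where $z=r_Je^{\bar\zeta/L+i\theta}$. Here $|z|<1$ because the series converges, and $|z|\to1$.

Polarization gives $\langle S\Lambda(\zeta),\Lambda(\zeta')\rangle\to0$. Under the second hypothesis, $\|S\Lambda(\zeta)\|\to0$. Integrating $\Lambda(i\tau)$ against $\hat\eta(\tau)$ proves both claims for the profiles $\eta e^{-\phi/2}$ with $\eta\in C_c^\infty(0,1)$. By Arzelà–Ascoli, along a subsequence such packets approximate any given packet arbitrarily well in norm. ∎

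From now on $|u|\le1$. Put $U_c(\theta)=\int u(re^{i\theta})h_c(r)^2d\mu$. Let $\Pi_E$ be the projection of $L^2(\mathbb T)$ onto the frequencies in $E$. Given a window, set
$$V_t(\theta)=\int u(re^{i\theta})(r/r_J)^{2Lt}h_x^2\,d\mu .$$
This is holomorphic in $t$ and bounded by $1$ for $0<\operatorname{Re}t<1$. For real $t$ we have $V_t=e^{\phi(t)}U_{x+Lt}$, and
$$e^{(\phi(t_n)+\phi(t_m))/2}\langle T_ue_n,e_m\rangle=\widehat V_{(t_n+t_m)/2}(m-n).\tag{3}$$
We will use that the translates and dilates of a fixed test function are uniformly bounded Fourier multipliers on $L^\infty(\mathbb T)$.

**Lemma 6.** *Suppose $\widetilde{T_u}\to0$. Let $J$ be a window, and let $c\in J$ have distance at least $\gamma L$ from its ends, where $\gamma>0$ is fixed. For every $\chi\in C_c^\infty(-1,1)$,*
$$\sup_\theta\Big|\sum_k\chi(k/L)\widehat U_c(k)e^{ik\theta}\Big|\to0 .$$
*In particular, $\|\Pi_{E'}U_c\Pi_E\|\to0$ if $\limsup\operatorname{diam}(E\cup E')/L<1$.*

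*Proof.* Take any sequence $\theta$. The functions $G(t)=\sum_k\chi(k/L)\widehat V_t(k)e^{ik\theta}$ are holomorphic and uniformly bounded in the strip. Let $\eta$ be a test function supported so close to $\frac12$ that $F(p,q)=\eta(\frac{p+q}2)\chi(q-p)$ is supported in $(0,1)^2$.

Expand $F$ in an absolutely convergent Fourier series on $[0,1]^2$. Applying (3) and Lemma 5 termwise, we get
$$\frac1L\sum_{n,m}F(t_n,t_m)\widehat V_{(t_n+t_m)/2}(m-n)e^{i(m-n)\theta}\to0.$$
For fixed $k=m-n$, the sum over $n$ is a Riemann sum of $\eta(t)\widehat V_t(k)$. This function is compactly supported and bounded in $C^2$, so the error is $O(L^{-2})$. There are $O(L)$ values of $k$. Hence $\int\eta G\to0$.

Every normal limit of $G$ therefore vanishes on an interval, and so vanishes identically. Evaluate at $t=(c-x)/L$. ∎

### 3.2. Reduction to Toeplitz matrices

The partition of frequencies in the next proof was suggested by the stopping time in [LW].

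**Lemma 7.** *Suppose $\widetilde{T_u}\to0$. Suppose also that $\|\Pi_JU_{c(J)}\Pi_J\|\to0$ for every window, where $c(J)$ is the midpoint. Then $T_u$ is compact.*

*Proof.* Fix $\epsilon>0$ and $0<\delta<\frac14$. Partition $[0,\infty)$ into consecutive intervals $I_k$ with $D(I_k)=\epsilon$. Cut each into three *parts* of relative lengths $\delta,1-2\delta,\delta$.

Define an isometry into $L^2$ by $We_n=h_{a(n)}e^{in\theta}$, where $a(n)$ is the midpoint of the part containing $n$. By (1) and angular orthogonality, $\|Wf-f\|\le\sqrt{2\epsilon}\,\|f\|$. So $T'=W^*uW$ satisfies $\|T'-T_u\|\le2\sqrt{2\epsilon}$.

Let $E\subset I_k$ and $E'\subset I_{k+p}$ be parts with midpoints $a,a'$. The corresponding block of $T'$ is
$$e^{-D(a,a')}\,\Pi_{E'}U_c\Pi_E,\qquad c=\tfrac{a+a'}2.\tag{4}$$
By superadditivity, its norm is at most $e^{-\epsilon(|p|-1)}$.

We claim that, for fixed $p$, the upper limit of this norm as $k\to\infty$ is at most $C\delta$, with $C$ absolute. By symmetry assume $a\le a'$. We may also assume that $D(a,a')$ is bounded.

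Let $J=[x,y]$ be the convex hull of $I_k\cup I_{k+p}$. For $t\in J$ we have $t-x\le\frac5\delta(\Delta_{I_k}(t)+(t-a)_+)$, and symmetrically for $y-t$. Hence
$$\Delta_J\le\tfrac5\delta\big(\Delta_{I_k}+\Delta_{I_{k+p}}+\Delta_{[a,a']}\big),$$
so $J$ is a window. The point $c$ has distance at least $\delta L/4$ from its ends. By Lemma 6 the block tends to zero, unless $\operatorname{diam}(E\cup E')/L\to1$.

In that remaining case, either $E$ is the first part of $I_k$ or $|I_k|=o(L)$. So $a-x\le\delta L/2+o(L)$, and likewise for $y-a'$. Therefore $c(J)=(1-s_0)a+s_0a'$ with $|s_0-\frac12|\le\delta$. The function
$$Z_s(\theta)=\int u\,h_a^{2-2s}h_{a'}^{2s}\,d\mu$$
is holomorphic and bounded by $1$ for $0<\operatorname{Re}s<1$. Thus $\|Z_{1/2}-Z_{s_0}\|_\infty\le C\delta$. The block (4) is $\Pi_{E'}Z_{1/2}\Pi_E$, while $Z_{s_0}$ is $U_{c(J)}$ times a number in $(0,1]$. The hypothesis now proves the claim.

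Consequently
$$\|T_u\|_{\rm ess}\le2\sqrt{2\epsilon}+9\sum_{p\in\mathbb Z}\min\{C\delta,e^{-\epsilon(|p|-1)}\}.$$
Let $\delta\to0$ and then $\epsilon\to0$. ∎

**Sufficiency in Theorem 1(b).** Under (E), every window lies in a window of length $(1+\delta)L$. Lemma 6 for the larger window gives the hypothesis of Lemma 7. ∎

### 3.3. Proof of Theorem 1(a)

Without (E), we must control the two far corners of the Toeplitz matrix. These are Hankel matrices, as in the study of Toeplitz operators on the Paley–Wiener space [Sm].

Let $\kappa_\lambda=\sqrt{1-|\lambda|^2}\,(\lambda^i)_{i\ge0}$. Bonsall's theorem [Bo] says that $\|\Gamma\|\le C\sup_{|\lambda|<1}\|\Gamma\kappa_\lambda\|$ for every Hankel matrix $\Gamma$. We need a localized form.

**Lemma 8.** *Let $\beta$ be finitely supported and $\Gamma_n=(\beta_{n+i+k})_{i,k\ge0}$. For $N\ge2$,*
$$\|\Gamma_N\|\le C\sup_{1-1/N\le|\lambda|<1}\|\Gamma_0\kappa_\lambda\|.$$

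*Proof.* Call the supremum $\epsilon$, and put $f_n(\lambda)=\sum_i\beta_{n+i}\lambda^i$. Then
$$G_n(\lambda):=\|\Gamma_n\kappa_\lambda\|^2=(1-|\lambda|^2)\sum_{k\ge n}|f_k(\lambda)|^2=(1-|\lambda|^2)\Big\|\frac{zf_n(z)-\lambda f_n(\lambda)}{z-\lambda}\Big\|_{H^2}^2 .$$
So $G_n+|\lambda f_n|^2$ is the Poisson integral of $|f_n|^2$. The average of these harmonic functions over $0\le n<N$ dominates $G_N$, and is at most $2\epsilon^2$ on $|\lambda|=1-1/N$. Thus $G_N\le2\epsilon^2$ inside this circle. Outside it, $G_N\le G_0\le\epsilon^2$. Apply Bonsall's theorem. ∎

Assume $\|T_uk_z\|\to0$, and let $J$ be a window with $D(J)\le A$. By Lemma 7 it suffices to show that $\|\Pi_JV_{1/2}\Pi_J\|\to0$.

Fix $\zeta\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$. By Lemma 6, only the two corners obtained by multiplying the entries by $\zeta(2(m-n\mp L)/L)$ matter. We treat the corner $m-n\approx L$. The other follows by reflecting $t\mapsto1-t$.

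Let $x^-<x$ be the frequency at which $\phi$ equals $2A+2$. It exists eventually, since $D(0,y)\to\infty$. The interval $[x^-,y]$ is a window. If $x-x^-\ge cL$, Lemma 6 for this window finishes the proof. So assume $x-x^-=o(L)$.

By (2), every interval $[x^-,b]$ with $2x-x^-\le b\le y$ has $D\ge1$, and hence is a window. In particular $N=\lceil x\rceil-X\to\infty$, where $X=\lceil x^-\rceil$. Put $Y=\lfloor y\rfloor$ and
$$\Gamma^\delta=\Big(\zeta\big(\tfrac{m-n-L}{\delta L}\big)\widehat V_{1/2}(m-n)\Big)_{m\le Y,\ n\ge X},\qquad \Gamma=\Gamma^{1/2}.$$
These are Hankel matrices in the indices $Y-m$ and $n-X$, and their norms are bounded independently of $\delta$. Fix $\delta<\frac1{10}$. Eventually $\Gamma^\delta$ is supported where both indices are at most $2\delta L$. Since $m-n\le L+o(L)$, Lemma 6 gives $\|\Gamma-\Gamma^\delta\|\to0$.

Our corner is a submatrix of $\Gamma_N$. By Lemma 8 it suffices to prove that $\|\Gamma\kappa_\lambda\|\to0$ whenever $\ell=(1-|\lambda|)^{-1}\ge N$.

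*Case $\ell\ge cL$.* The support of $\Gamma^\delta$ gives $\limsup\|\Gamma\kappa_\lambda\|\le C\sqrt{\delta/c}$. Let $\delta\to0$.

*Case $\ell=o(L)$.* Fix $M\ge4$ and truncate $\kappa_\lambda$ to the frequencies $n$ in the window $I=[x^-,x^-+M\ell]$. This costs $O(e^{-M})$. Up to $o(1)$, only the rows with $Y-m\le2\delta L$ contribute. On these rows and columns the entries of $\Gamma$ are $\widehat V_{1/2}(m-n)$.

Cauchy's estimates give $V_{1/2+\sigma}=\sum\sigma^kW_k$ with $\|W_k\|_\infty\le2^k$. On our rectangle, $\sigma=(t_n+t_m-1)/2$ is a Schur multiplier of norm at most $2\delta$. So we may replace the entries by those in (3), at a cost of $O(\delta)$ in operator norm. The resulting vector has norm at most $\|T_uf\|$, where
$$f=\sqrt{1-|\lambda|^2}\sum_{n\in I}\lambda^{n-X}e^{\phi(t_n)/2}e_n .$$
Up to a unimodular constant, $f$ is a packet on $I$ with bounded convex profile. So $\|T_uf\|\to0$ by Lemma 5. Let $\delta\to0$ and $M\to\infty$. ∎

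### 3.4. Self-concordance implies (AZ)

The hypothesis says that $\rho=(\psi'')^{-1/2}$ is Lipschitz on $[1,\infty)$. Give this half-line the length element $d\sigma=dt/\rho$. Its total length is infinite, since $\rho=O(t)$.

If $D(J)\le A$ and $t\in J\subset[1,\infty)$, then (1) gives $2A\ge\int_0^{L/4}\tau(\rho(t)+C\tau)^{-2}d\tau$. Hence
$$L\le C_A\,\rho(t)\qquad(t\in J),\tag{5}$$
and $\sigma(J)$ is bounded. Conversely, $|d\log\rho|\le C\,d\sigma$ shows that $D(J)\asymp\sigma(J)^2$ when $\sigma(J)$ is bounded. So windows are the sequences of intervals going to infinity with $\sigma(J)\asymp1$. By (5), a window enlarged at both ends by a small fixed proportion is still a window.

Identify $e_n$ with $e^{in\theta}\in L^2(\mathbb T)$, and extend operators by zero. Grade the basis by the integer part of $\sigma([1,n])$, with $e_0$ in degree $0$. Call an operator *banded* if it has finitely many nonzero block diagonals. The bound on (4) holds for every $|u|\le1$. So each $T_u$, and hence each $S\in\mathfrak T$, is a norm limit of banded operators. This has two consequences.

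- Given a window $J$ and $\epsilon>0$, some window $J'\supset J$ satisfies $\|(1-\Pi_{J'})S\Pi_J\|+\|\Pi_JS(1-\Pi_{J'})\|<\epsilon$.
- The Fejér means of the block diagonals converge to $S$ in norm. So $S$ is compact if $\|\Pi_JS\Pi_J\|\to0$ for all windows.

Let $M_k$ be multiplication by $e^{ik\theta}$. We claim that for every $S\in\mathfrak T$ and every window,
$$\|\Pi_J[S,M_k]\Pi_J\|\to0\qquad\text{if }k=o(L).\tag{6}$$
By (1) and (5), $\sup_{n\in J}\|h_{n\pm k}-h_n\|\to0$. So on the span of the $e_n$ with $n\in J$, the shift $e_n\mapsto e_{n\pm k}$ is close in norm to multiplication by $e^{\pm ik\theta}$ on the disc. That multiplication commutes with $u$, which proves (6) for $T_u$. The first consequence above extends (6) to products, and it passes to sums and norm limits.

Now suppose $\widetilde S\to0$, and let $J_0$ be a window. Enlarge it proportionally at both ends to a window $J$. Take a real $\eta\in C_c^\infty(0,1)$ with $\eta(t_n)=1$ for $n\in J_0$. Let $X=\eta S\eta$, where $\eta$ acts as the diagonal matrix $(\eta(t_n))$. By (6), $\|[X,M_k]\|\to0$ for $k=o(L)$.

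The integral kernel of $X$ is $X(\theta,\theta')=L\langle Sf_{\theta'},f_\theta\rangle$, where $f_\theta$ is the packet with profile $\eta$ and centre $\theta$. It is $O(L)$ everywhere. By Lemma 5 it is $o(L)$ when $\theta-\theta'=O(1/L)$. The average
$$X_q=\frac1q\sum_{|k|<q}\Big(1-\frac{|k|}q\Big)M_kXM_{-k}$$
has kernel bounded by $|X(\theta,\theta')|\min\{1,C(q|\theta-\theta'|)^{-2}\}$. Schur's test gives $\|X_q\|\to0$ for $q=\lceil\delta L\rceil$ and every fixed $\delta>0$. By a diagonal argument this also holds for some $q=o(L)$, and then $\|X-X_q\|\to0$. Thus $\|\Pi_{J_0}S\Pi_{J_0}\|\le\|X\|\to0$. ∎

### 3.5. Necessity in (b) and (c)

Consider intervals with $D(J)\le A$, $x\to\infty$ and $L\to\infty$. Say that they have a *left wall* if $\phi(-\delta)\to\infty$ for every $\delta>0$, where $\phi=\infty$ at negative frequencies. Define a *right wall* using $\phi(1+\delta)$.

Put $s=L\log(r/r_J)$ and $\nu=h_x^2\mu$. Then $h_{x+Lt}=e^{ts-\phi(t)/2}h_x$ and $\int e^{2ts}d\nu=e^{\phi(t)}$. For $\frac18\le t\le\frac78$ we have $\int_{|s|>M}e^{2ts}d\nu\le2e^{-M/4}$. So we can fix $M$, and choose radii $b<1$, such that the indicator $w$ of $\{|s|\le M,\ r\le b\}$ satisfies
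$$\int we^{2ts}d\nu\ge\tfrac14e^{-2A}\qquad(\tfrac18\le t\le\tfrac78).\tag{7}$$
The supports of $w$ are compact and tend to the circle.

We have $\|wh_n\|^2\le e^{2M|t_n|-\phi(t_n)}$. By convexity, a left wall therefore forces $\|wh_n\|\to0$ uniformly for $t_n\le-\delta$. A right wall does the same for $t_n\ge1+\delta$.

For $z\ne0$ let $p(t)=|z|^{2t}e^{-\psi(t)}/K(z)$, so that $p(n)=|\langle k_z,e_n\rangle|^2$. The function $\log p$ is concave, and is within $2A$ of an affine function on $J$. Since $\sum p(n)=1$,
$$p\le C/L\quad\text{on the middle half of }J,\text{ uniformly in }z.\tag{8}$$

**If (E) fails.** There are intervals $J_j$ with $D(J_j)\le A$ whose two one-sided enlargements by $L/j$ both have $D>j$. The remarks after (1) give $x\to\infty$ and $L\to\infty$, and (2) shows that both walls are present.

Let $\ell=\lfloor y\rfloor-\lceil x\rceil$ and $u=we^{i\ell\theta}$. Then
$$T_ue_n=\alpha_ne_{n+\ell},\qquad \alpha_n=\int wh_nh_{n+\ell}\,d\mu\le\min(\|wh_n\|,\|wh_{n+\ell}\|).$$
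By (7), $\alpha_{\lceil x\rceil}$ is bounded below. The walls give $\alpha_n\to0$ uniformly for $|t_n|\ge\delta$. By (8) and log-concavity,
$$|\widetilde{T_u}(z)|\le\sum_n\alpha_n\sqrt{p(n)p(n+\ell)}\le o(1)+\sum_{|t_n|<\delta}p(n+\ell/2)\le o(1)+C\delta.$$
Lemma 4 produces a noncompact Toeplitz operator with vanishing Berezin transform. This completes (b).

**If self-concordance fails.** Take a window with $D(J)=1$ such that $|\psi'''|/(\psi'')^{3/2}\to\infty$ at its midpoints. This ratio equals $|\phi'''(\frac12)|/\phi''(\frac12)^{3/2}$.

Suppose $\phi$ were bounded on some $[-\delta,1+\delta]$ along a subsequence. Then the functions $\int e^{2ts}d\nu$ would have a normal limit $\Phi$ in the strip $-\delta<\operatorname{Re}t<1+\delta$. So $\phi'(\frac12)$ would converge to some $m_0$, and $\phi'''(\frac12)$ would be bounded, forcing $\phi''(\frac12)\to0$.

But $\phi'(\frac12)$ and $\phi''(\frac12)$ are the mean and variance of $2s$ under the probability measure $e^{s+1}\nu$. Hence $\Phi(\frac12+i\tau)=e^{im_0\tau-1}$, and so $\Phi(t)=e^{m_0(t-1/2)-1}$. This contradicts $\Phi(0)\Phi(1)=1$.

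Thus a subsequence has a wall, say on the left. As in §3.3, the frequency to the left of $x$ at which $\phi=2$ exists and tends to infinity. Since $\psi'\to0$, there are integers $n<x$ with $\phi(t_n)\to2$. The wall gives $t_n\to0$.

Put $R=|t_n|^{-1/2}$. Let $u$ be the indicator of $\{s\le-R,\ r\ge a\}$, where $a\to1$ so slowly that $\int_{r<a}h_n^2d\mu\to0$. Then $T_ue_m=\beta_me_m$, with
$$\beta_n\ge1-e^{2|t_n|R-\phi(t_n)}-o(1)\to1-e^{-2},\qquad \beta_m\le e^{2-2\delta R}\to0\quad(t_m\ge\delta).$$

Now let $\ell=\lfloor L/2\rfloor$ and $v=we^{-i\ell\theta}$, and define $\alpha_m$ as before. Then $T_uT_v$ sends $e_{m+\ell}$ to $\alpha_m\beta_me_m$ and annihilates $e_0,\dots,e_{\ell-1}$. By (7), $\alpha_n\beta_n$ is bounded below. On the other hand, $\alpha_m\beta_m\to0$ uniformly for $|t_m|\ge\delta$. By (8),
$$\|T_uT_vk_z\|^2=\sum_m\alpha_m^2\beta_m^2\,p(m+\ell)\le o(1)+C\delta.$$
By Lemma 4, condition 2 of (c) fails.

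For a right wall, replace $t,s,\ell,\nu$ by $1-t,-s,-\ell,h_y^2\mu$, and cut $u$ off at radii less than $1$. Since condition 1 trivially implies condition 2, Theorem 1 is proved. ∎

### 3.6. Examples

**Doubling weights.** A weight $\omega\in\widehat{\mathcal D}$ satisfies $\psi(t/2)-\psi(t)\le C$ and $e^{\psi(t)}\asymp\int_{1-1/t}^1\omega$ for $t\geq1$; see [LW, §1.2]. So it lies in $\mathcal D$ exactly when $\psi(t)-\psi(Qt)\ge1$ for some $Q$ and all $t\ge1$. Since $\psi$ decreases,
$$D(x,y+L)\le\tfrac12(\psi(x)-\psi(y))\le D(x,y)+C.$$
This gives (E). If $\omega\in\mathcal D$, it also shows that windows have $y=O(x)$. Then $[x/2,2y]$ is a window, so there are no walls, and §3.5 gives self-concordance. If $\omega\notin\mathcal D$, there are $x_j\ge1$ with $D(x_j,jx_j)\le1$. This is incompatible with (5) and $\rho=O(t)$.

**Subharmonic potentials.** Suppose $\omega=e^{-V}$ with $V$ radial and subharmonic. Then $\psi''$ and $\psi'''$ are the second and third central moments of a log-concave distribution. Such distributions have bounded skewness (see [BE]), so (AZ) holds.

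**Failure of (E).** Let $\mu=\sum_{j\ge1}e^{-4^j}\mu_j$, where $\mu_j$ is a smooth probability density supported in $\{4^{-j}\le-2\log r\le4^{-j}+4^{-2j-1}\}$. Then
$$\psi(t)=-\min_j(4^j+4^{-j}t)+O(1).$$
The intervals $[4^{2j-1},4^{2j+1}]$ have bounded $D$, while either enlargement by $\delta L$ has $D\ge c\delta4^j-C$.

## 4. Proof of Theorem 2

### 4.1. A criterion

Let the weight be $e^{-V}$. Let $g$ be the Levi form of $\log K$, and put $d\lambda=Ke^{-V}dv$. Consider three conditions.

**(H1)** For each $z$ there are a holomorphic embedding $\Phi_z:\mathbb B\to\Omega$ of the unit ball, with $\Phi_z(0)=z$, and a zero-free holomorphic function $j_z$ on $\mathbb B$. Uniformly in $z$, the metric $\Phi_z^*g$ is comparable to the Euclidean one, $\Phi_z^*\lambda\asymp dv$, and $|j_z|^2K\circ\Phi_z\asymp1$.

**(H2)** $\|(1-P)f\|^2\le C\int|\bar\partial f|_g^2e^{-V}dv$ for all $f\in L^2$ with $\bar\partial f\in L^2_{\rm loc}$.

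**(H3)** For each $\epsilon>0$ there is a family of real Lipschitz functions $\varphi_a$, indexed by a measure space, such that
$$\int\varphi_a^2\,da=1,\qquad\int|d\varphi_a|_g^2\,da\le\epsilon^2,\qquad\sup_z\lambda\{w:\kappa(z,w)\ne0\}<\infty,$$
where $\kappa(z,w)=\int\varphi_a(z)\varphi_a(w)\,da$.

Condition (H3) is a variant of Yu's property A. Slowly varying partitions of unity are used on symmetric domains in [Su, Ha].

**Proposition 9.** *Conditions (H1)–(H3) imply (AZ), and $k_z\to0$ weakly.*

*Proof.* Put $B_z=\Phi_z(\frac12\mathbb B)$. It is relatively compact and lies between two $g$-balls about $z$ of fixed radii. So $g$ is complete, and $B_z$ leaves compact sets when $z$ does.

For $f\in A^2$ let $f^z=j_z\cdot f\circ\Phi_z$. Then $|f^z(\zeta)|\asymp|\langle f,k_{\Phi_z(\zeta)}\rangle|$. The mean value inequality gives $|\langle f,k_z\rangle|\le C\|1_{B_z}f\|$. Hence $k_z=Pb_z$ for some $b_z$ supported in $B_z$ with $\|b_z\|\le C$. In particular $k_z\to0$ weakly.

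*Commutators.* Suppose $\int\varphi_a^2\,da\le1$ and $\int|d\varphi_a|_g^2\,da\le\epsilon^2$. Define $\mathcal Mf=(\varphi_af)_a$, and let operators act on families componentwise. By (H2), $\|(1-P)\mathcal MP\|\le C\epsilon$. For holomorphic $f_a$,
$$\Big|\bar\partial\int\varphi_af_a\,da\Big|_g^2\le C\epsilon^2\int|f_a|^2da,$$
so also $\|(1-P)\mathcal M^*P\|\le C\epsilon$. Thus $\|\mathcal MP-P\mathcal M\|\le C\epsilon$.

The map $\mathcal M$ intertwines multiplication operators exactly. Extend $S\in\mathfrak T$ by zero to $L^2$. It follows that
$$\|\mathcal MS-S\mathcal M\|\to0\quad\text{as }\epsilon\to0,\ \text{uniformly over such families.}\tag{9}$$

*Matrix coefficients.* Suppose $\widetilde S\to0$. We claim that
$$\sup_w|\langle Sk_w,k_z\rangle|\to0.\tag{10}$$
Take sequences $z,w$, with $z$ leaving compact sets.

If $\operatorname{dist}_g(z,w)\to\infty$, use the single function $\varphi=(1-\epsilon\operatorname{dist}_g(\cdot,B_z))_+$. Eventually $\langle Sk_w,k_z\rangle=\langle[\varphi,S]b_w,b_z\rangle$, which is small by (9).

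If the distance stays bounded, put $f=S^*k_z$. Polarization in the chart $\Phi_z$ gives $f^z\to0$ locally uniformly. If $z'$ is within a small fixed distance of $z$, then $f^{z'}\to0$ near $0$, and hence locally uniformly on $\mathbb B$ by Vitali's theorem. A bounded number of such steps reaches $w$. This proves (10).

*Compactness.* With the families from (H3), $\mathcal M$ is an isometry, so (9) gives $\mathcal M^*S\mathcal M\to S$ in norm. Under the unitary $f\mapsto f/\sqrt K$ onto $L^2(\lambda)$, the operator $\mathcal M^*S\mathcal M$ has kernel $\kappa(z,w)\langle Sk_w,k_z\rangle$. This kernel is bounded, and the supports of its rows and columns have uniformly bounded measure.

The part of the kernel with $z$ in a compact set is therefore Hilbert–Schmidt. If that set is large, the rest has small norm by (10) and Schur's test. So $\mathcal M^*S\mathcal M$ is compact, and so is $S$. ∎

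### 4.2. Convex domains and log-concave weights

**(H1).** We use an affine normalization in the spirit of Frankel [Fr]. Translate $z$ to $0$, and subtract from $V$ a supporting affine function at that point. This changes $A^2$ by a unitary multiplication and leaves $g$ and $\lambda$ unchanged. Now $V\ge0=V(0)$.

The open convex set $U=\{w\in\Omega:V(w)<1\}$ contains no complex line. Otherwise $\Omega$ and $V$ would be invariant under translation along that line, and Fubini's theorem would give $A^2=\{0\}$.

So the compact set of complex-linear forms $\ell$ with $\operatorname{Re}\ell<1$ on $U$ spans the dual space. Choose $d$ of them with determinant of maximal modulus, and use them as coordinates $w_i$. By Cramer's rule, every other such form has coefficients of modulus at most $1$. Separation then gives
$$d^{-1/2}\mathbb B\subset U\subset\{\operatorname{Re}w_i<1\text{ for all }i\}.$$
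Thus $0\le V<1$ on $d^{-1/2}\mathbb B$. By convexity, $V\ge(\operatorname{Re}w_i)_+-1$ on $\Omega$ for every $i$.

With $b=1/(6d)$, put
$$F=\prod_i\Big(\frac{e^{bw_i}-1}{bw_i}\Big)^3.$$
Then $|F|^2e^{-V}\le C\prod_i(1+|w_i|)^{-6}$. So $F$ and all $w_iF$ have norms bounded in terms of $d$.

On $\frac12d^{-1/2}\mathbb B$, the mean value inequality and Cauchy's estimates bound $K$ and its derivatives. The extremal characterizations of $K$ and $g$, tested on $F$ times affine functions, bound both from below there. This proves (H1) with affine charts. It also shows that $g$, $g^{-1}$, $\nabla g$, $\nabla\log K$ and $\nabla V$ are uniformly bounded in these charts, the last by convexity.

**(H2).** We use the twisting argument of Berndtsson and Charpentier [BC]. The normalization changes $\Psi=\log K-V$ only by a constant. So $|\bar\partial\Psi|_g\le C_0$ almost everywhere. Fix $0<\tau\le\frac12$ with $\tau C_0^2\le\frac12$.

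On a convex domain $\Omega'\Subset\Omega$, let $v$ be the solution of $\bar\partial v=\bar\partial f$ that is minimal in $L^2(e^{-V-\tau\Psi})$. Then $ve^{\tau\Psi}$ is orthogonal to the holomorphic functions in $L^2(e^{-V-2\tau\Psi})$. The function $V+2\tau\Psi=(1-2\tau)V+2\tau\log K$ has Levi form at least $2\tau g$. Hörmander's estimate for minimal solutions gives
$$\int_{\Omega'}|v|^2e^{-V}\le\frac1{2\tau}\int_{\Omega'}|\bar\partial f+\tau v\bar\partial\Psi|_g^2e^{-V}\le\frac1\tau\int_{\Omega'}|\bar\partial f|_g^2e^{-V}+\frac12\int_{\Omega'}|v|^2e^{-V}.$$
Absorb the last term, exhaust $\Omega$, and take a weak limit.

**(H3).** Here the affine group takes the place of the automorphisms of $\Omega$. Pairs consisting of a point and a positive Hermitian form make up the homogeneous space $\mathrm{Aff}(\mathbb C^d)/U(d)$. Give it an invariant Riemannian metric. By invariance and the bounds in the charts, the map $z\mapsto(z,g(z))$ is Lipschitz from $(\Omega,g)$.

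Let $G$ be the group of affine maps whose linear part is upper triangular with positive diagonal. It acts simply transitively on this homogeneous space. We obtain a smooth map $\gamma:\Omega\to G$ with $|\gamma^{-1}d\gamma|_g\le C$, where $\gamma(z)$ takes $0$ to $z$ and the Euclidean form to $g(z)$.

The group $G$ is solvable, hence amenable. So its left regular representation $\pi$ has compactly supported unit vectors $\xi_0$ that are almost invariant under any given compact set. Fix $k\in C_c^\infty(G)$ with integral $1$, and let $\xi$ be $k*\xi_0$ normalized. For $Y$ in the Lie algebra, $d\pi(Y)k$ has integral $0$. Hence we can arrange that $\xi\in C_c^\infty(G)$ is real and $\|d\pi(Y)\xi\|\le\epsilon|Y|$.

Put $\varphi_a(z)=\xi(\gamma(z)^{-1}a)$ for $a\in G$, and use left Haar measure. Then $\int\varphi_a^2\,da=1$ and $\int|d\varphi_a|_g^2\,da\le C\epsilon^2$.

If $\kappa(z,w)\ne0$, then $\gamma(z)^{-1}\gamma(w)$ lies in a fixed compact set. So $w$ lies in the image under $\gamma(z)$ of a fixed ball, and $\det g(w)\asymp\det g(z)$. By (H1), $d\lambda\asymp\det g\,dv$. Hence the set of such $w$ has bounded $\lambda$-measure. This proves Theorem 2(a). ∎

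### 4.3. Finite type in $\mathbb C^2$

These domains have bounded intrinsic geometry in Zimmer's sense. Conditions (H1), with $j_z=\det\Phi_z'$, and (H2) are stated for such domains in [Zi, §3]. By [Zi, §§2–3], $g$ is bi-Lipschitz to the Kobayashi metric, and any ball of a given radius is covered by boundedly many balls of any smaller given radius. In particular, balls of a given radius have bounded $\lambda$-measure.

The Kobayashi distance is Gromov hyperbolic by Fiacchi's theorem [Fi]. A geodesic Gromov hyperbolic space with this covering property embeds quasi-isometrically in a real hyperbolic space [BS]. So $(\Omega,g)$ has finite asymptotic dimension.

Thus there is an $n$ such that, for every $R$, some uniformly bounded open cover $(U_a)$ has multiplicity at most $n$ and contains each $R$-ball in one of its members. Let $d_a=\operatorname{dist}_g(\cdot,\Omega\setminus U_a)$ and $\varphi_a=d_a/(\sum_bd_b^2)^{1/2}$. Then $\sum_a|d\varphi_a|_g^2\le Cn/R^2$, which gives (H3). ∎

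## 5. Proof of Theorem 3

Put $F=(x^2-y^4)(y^2-x^4)$. The curve $F=0$ has four branches at the origin, in two tangent pairs. Along each branch, $\Omega$ contains a long annular neck. We construct one holomorphic function concentrated on each pair of necks. No reproducing kernel sees both functions, but the residue theorem lets a product of Toeplitz operators send one to the other. Logarithmic effects of this kind in $\mathbb C^3$ go back to Herbort [He].

On $\overline\Omega$ we have $|x|,|y|\le\frac12$, so $|F|<\frac1{10}$ and $|xF_x+yF_y|<\frac12$. Hence the plurisubharmonic defining function has positive radial derivative on $\partial\Omega$. So $\Omega$ is star-shaped and pseudoconvex with real-analytic boundary. It has finite type by [DF]. Bounded holomorphic functions are dense [Ca] and $K(z)\to\infty$ [Pf], so $k_z\to0$ weakly.

We identify a function $f$ with the form $f\,dx\wedge dy\wedge dw$. Then $L^2$ norms can be computed in any holomorphic coordinates.

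### Step 1: the necks

Let $N\to\infty$, and put $\epsilon=e^{-N}$, $t=\epsilon^{12}$, $a=\sqrt{1-t^2}$ and $s=\sqrt{1-|w|^2}$. Define a map to the unit ball $\mathbb B\subset\mathbb C^2$ by
$$\pi=\Big(\frac{tF}{1-aw},\frac{w-a}{1-aw}\Big).$$
Then $d\pi:=d\pi_1\wedge d\pi_2=\kappa\,dF\wedge dw$, where $\kappa=t^3(1-aw)^{-3}$. Also
$$1-|F|^2-|w|^2=t^2\frac{1-|\pi|^2}{|1+a\pi_2|^2},\qquad s^2=t^2\frac{1-|\pi_2|^2}{|1+a\pi_2|^2}.\tag{11}$$
The measure $d\varpi=|\kappa|^2s^2\,dA(w)$ equals $(1-|\pi_2|^2)\,dA(\pi_2)$. Hence
$$\int\big(1+|\log(s/t)|\big)\,d\varpi\le C.\tag{12}$$

Consider the annuli
$$A=\{N^2\epsilon^2<|\xi|<\epsilon/N^2\},\qquad A^+=\{N\epsilon^2<|\xi|<\epsilon/N\}.$$
Let $y\in A^+$ and $|\zeta|<Nt$, so that $\zeta=o(|y|^6)$. By Rouché's theorem, $F(x,y)=\zeta$ has exactly two solutions with $|x|\le|y|$. They are $x=\pm y^2(1+o(1))$.

So the part of $\Omega$ where $|x|\le|y|$, $y\in A^+$ and $s<Nt$ splits into two necks $\mathcal N_1,\mathcal N_2$, corresponding to the signs $+$ and $-$. On them put $\xi=y$. Exchanging $x$ and $y$ gives $\mathcal N_3,\mathcal N_4$, with $\xi=x$.

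On each neck, $(\xi,\pi)$ are holomorphic coordinates. By (11), their range contains $A^+\times b\mathbb B$, where $b=1-1/N$. Differentiating $F$ gives
$$\frac{d\xi}\xi\wedge d\pi=\mp2xy\,\kappa\,(1+o(1))\,dx\wedge dy\wedge dw,\tag{13}$$
with the upper sign on $\mathcal N_1,\mathcal N_2$ and the lower sign on $\mathcal N_3,\mathcal N_4$.

Let $c_N^{-2}=\int_A|\xi|^{-2}dA\sim2\pi N$. Define $Q_p:L^2(\mathbb B)\to L^2(\Omega)$ by
$$Q_p\phi=c_N\,\phi(\pi)\,\frac{d\xi}\xi\wedge d\pi$$
on the part $A\times b\mathbb B$ of $\mathcal N_p$, and by zero elsewhere. The four ranges are orthogonal, and $Q_p^*Q_p=1_{b\mathbb B}$.

### Step 2: holomorphic test functions

For a holomorphic polynomial $\phi$ put
$$f_\phi=-2c_Ny^3\kappa\,\phi(\pi),\qquad g_\phi=2c_Nx^3\kappa\,\phi(\pi),\qquad h=c_Nxy\,\kappa .$$
We claim that
$$\|h\|\le C,\qquad\|xyh\|\to0,\qquad\|f_\phi-(Q_1-Q_2)\phi\|+\|g_\phi-(Q_3-Q_4)\phi\|\to0.\tag{14}$$

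On a slice of $\Omega$ with $w$ fixed, $|F|<s$ and $|x|,|y|<s^{1/12}$. Where $|x|\le|y|$, this forces $|x^2-y^4|<2s/|y|^2$. For fixed $y$, the set of such $x$ has area at most $C\min(|y|^2,\,s|y|^{-2},\,s^2|y|^{-8})$. Integrating over this set gives
$$\int|xy|^2dA(x)\le C\min\Big(|y|^6,\frac{s^2}{|y|^2}\Big),\qquad\int|y|^6dA(x)\le C\min\Big(s|y|^4,\frac{s^2}{|y|^2}\Big).\tag{15}$$
By symmetry, the integral of $|xy|^2$ over the whole slice is $O(s^2\log(2/s))$. That of $|xy|^2(|x|^2+|y|^2)$ is therefore $O(s^2)$. With (12), this proves the first two claims.

By (13), $f_\phi=(1+o(1))(Q_1-Q_2)\phi$ on the parts $A\times b\mathbb B$ of the first two necks. Since $|f_\phi|\le C_\phi|f_1|$, it remains to bound $\int|f_1|^2$ on the rest of $\Omega$. There are four regions.

- Where $|y|<|x|$, we have $|y|^6\le|xy|^2|y|^2$. The contribution is $O(1/N)$.
- Where $|x|\le|y|$ and $y\notin A$, (15) bounds the slice integral of $|y|^6$ by $Cs^2(\log N+|\log(s/t)|)$. The contribution is $O(N^{-1}\log N)$.
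- Where $|x|\le|y|$, $y\in A$ and $s\ge Nt$, the contribution is at most $C\varpi\{s\ge Nt\}$. This tends to $0$ by (12).
- The remainder lies in the two necks, over $A\times(\mathbb B\setminus b\mathbb B)$. By (13) it contributes at most $C\operatorname{vol}(\mathbb B\setminus b\mathbb B)$.

The argument for $g_\phi$ is symmetric, so (14) holds.

### Step 3: periods

Let $\chi$ be multiplication by $e=1_{\frac12\mathbb B}$ on $L^2(\mathbb B)$. Let $\chi_p$ be the indicator of the part $A\times\frac12\mathbb B$ of $\mathcal N_p$. Put $R_p=PQ_p\chi$. From now on, $o(1)$ for operators refers to the operator norm.

For $f\in A^2(\Omega)$, write $f=G_p\,d\xi\wedge d\pi$ on $\mathcal N_p$. On $b\mathbb B$,
$$Q_p^*f=\frac1{2\pi i\,c_N}\oint G_p\,d\xi .$$
So $Q_pQ_p^*f$ is the $\xi^{-1}$ term of the Laurent series. Every other term has norm over $A$ at most $1/N$ times its norm over $A^+$. By orthogonality of the terms,
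$$T_{\chi_p}=R_pR_p^*+o(1).\tag{16}$$

Next fix $\pi\in\frac12\mathbb B$. This fixes $w$ and the value $\zeta$ of $F$. For almost every $\pi$, $\zeta$ is a regular value. For a radius $r\in A$, the compact bordered curve $\{F=\zeta,\ \max(|x|,|y|)\le r\}\times\{w\}$ lies in $\Omega$, by (11). Its boundary consists of the four positively oriented circles $|\xi|=r$.

The form $f\kappa^{-1}dx/F_y=-f\kappa^{-1}dy/F_x$ is holomorphic on this curve, and equals $G_p\,d\xi$ on the $p$-th neck. By Stokes' theorem the four periods sum to zero. Thus
$$R_1+R_2+R_3+R_4=0.\tag{17}$$

Finally, $Q_p^*f$ is holomorphic on $b\mathbb B$ and zero outside. For such a function $\phi$, the Bergman projection of the ball is $P_{\mathbb B}\phi=b^4\phi(b^2\,\cdot)$. On $\frac12\mathbb B$ this differs from $\phi$ by $o(1)\|\phi\|$. Taking adjoints gives
$$R_p=PQ_pH+o(1),\tag{18}$$
where $H=P_{\mathbb B}\chi$ is a fixed compact operator.

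### Step 4: the product

Put $X=R_1-R_2$, $Y=R_3-R_4$ and $Z=R_1+R_2$. By (14), (18) and the compactness of $H$,
$$X=(Q_1-Q_2)H+o(1),\qquad Y=(Q_3-Q_4)H+o(1).\tag{19}$$
Since $Z^*=\chi(Q_1+Q_2)^*$ on $A^2$, the operators $X^*Y$, $Z^*X$ and $Z^*Y$ are all $o(1)$.

Let $u_N=\chi_1-\chi_2$ and $v_N=\chi_3-\chi_4$. By (16) and (17),
$$T_{u_N}=\tfrac12(XZ^*+ZX^*)+o(1),\qquad T_{v_N}=-\tfrac12(YZ^*+ZY^*)+o(1).$$
Therefore
$$S_N:=T_{u_N}T_{v_N}=-\tfrac14XZ^*ZY^*+o(1).$$

*The norms of $S_N$ are bounded below.* We have $H^*He=e/16$. By (19), both $X^*Xe$ and $Y^*Ye$ tend to $e/8$. So
$$\langle S_NYe,Xe\rangle=-\|Ze\|^2/256+o(1).$$
By (13), $\langle Ze,h\rangle=\langle(Q_1+Q_2)e,h\rangle\to-\operatorname{vol}(\frac12\mathbb B)$. Since $\|h\|\le C$, we get $\liminf\|S_N\|>0$.

*The Berezin transforms tend to zero uniformly.* At every point of $\Omega$,
$$|f_1g_1|=4|h|\,|xyh|\le4\|h\|\,\|xyh\|\,K.$$
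By (14), $\min(|f_1|,|g_1|)/\sqrt K\to0$ uniformly. Approximate $H$ within $\eta$ by a finite rank operator whose range consists of polynomials. Then (14) and (19) give, uniformly in $z$,
$$\|X^*k_z\|\le2\eta+o(1)+C_\eta|f_1(z)|/\sqrt{K(z)}.$$
The same holds for $Y$ and $g_1$. Hence $\min(\|X^*k_z\|,\|Y^*k_z\|)\to0$ uniformly, and so $\sup_z|\widetilde S_N(z)|\to0$.

The supports of $u_N$ and $v_N$ are compact and tend to the boundary point $(0,0,1)$. Lemma 4 completes the proof. ∎
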